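# Ulam stability in the rank metric and a problem of Kazhdan and Ziegler

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a map from an amenable group to the invertible operators on a vector space over any field. Suppose that $f(gh)-f(g)f(h)$ always has rank at most $r$. We prove that $f$ is within rank $Cr$ of a representation on a space with at most $Cr$ additional dimensions, where $C$ is an absolute constant. This is the rank-metric analogue of Kazhdan's theorem on $\varepsilon$-representations, and it was open even for $\mathbb Z$. We deduce that a map from any abelian group to matrices, with additive defect of rank at most $r$, is within rank $O(r)$ of a homomorphism. This solves a problem of Kazhdan and Ziegler. We also prove flexible stability of $\mathrm{SL}_d(\mathbb Z)$, $d\ge3$, over algebraically closed fields, and we determine which amenable groups are strictly stable. The main tool is the rounding by density filtrations that Bartholdi recently used for amenability of Hopf algebras.

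## 1. Introduction

Throughout, $k$ is a field and $r\ge0$ is an integer. Groups are discrete, and vector spaces may have infinite dimension. The *defect* of $f\colon G\to \mathrm{GL}(V)$ and the *additive defect* of $A\colon G\to\operatorname{Hom}(E,F)$ are, respectively,
$$\sup_{g,h}\operatorname{rk}\big(f(gh)-f(g)f(h)\big),\qquad \sup_{g,h}\operatorname{rk}\big(A(gh)-A(g)-A(h)\big).$$

### Previous results

**The additive problem.** For abelian $G$, Kazhdan and Ziegler [KZ] define $R(G,r,k)$ to be the least $R$ such that every operator-valued map of additive defect at most $r$ is uniformly within rank $R$ of a homomorphism. Using the inverse theorem for the Gowers norms, they proved finiteness when $k=\mathbb F_p$, $p\ge5$, and $G$ is a countable $\mathbb F_p$-vector space. They asked for a bound linear in $r$ and independent of $k$. They could not decide whether $R(\mathbb Z,2,\mathbb C)$ is finite.

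For $G=\mathbb Z$, the known cases are $r=1$ (see [KZ, STV]) and diagonal matrices in characteristic zero, with the bound $28r$ [DESTV]. For $G=\mathbb F_p^n$ and $k=\mathbb F_p$, Green and Peluse [GP, Proposition 1.2] very recently obtained rank bounds linear in $r$, with constants depending on $p$. This is the core of their polynomial $U^4$ inverse theorem. They report that Albinhassan, Kelbel, Mercuri and Michalewski obtain, in the same setting, a bound independent of the odd prime $p$.

**The multiplicative problem.** Approximate representations of amenable groups are close to representations in the operator norm [Kaz]. If a small increase in dimension is allowed, which is called *flexible* stability, the same holds in the Hilbert–Schmidt norm [GH, DOT] and for permutations [BC].

For the rank metric, Bachner [Bac] showed that nonabelian free groups are not flexibly stable, and that many higher-rank lattices are not strictly stable over $\mathbb C$. He records three gaps:

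- It is unknown whether $\mathbb Z$ is uniformly stable over any field.
- The known bounds for finite groups depend on the order of the group.
- Flexible stability of higher-rank lattices is open.

### New results

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $G$ be amenable, let $V$ be a vector space over any field $k$, and let $f\colon G\to\mathrm{GL}(V)$ have defect at most $r$. Then there are $s\le Cr$ and a homomorphism $\rho\colon G\to \mathrm{GL}(V\oplus k^s)$ such that*
$$\operatorname{rk}\big(\rho(g)-f(g)\oplus1\big)\le Cr\qquad\text{for all }g\in G.$$

Dividing by $\dim V$, we see that the class of amenable groups is uniformly flexibly stable in the normalized rank metric, with a linear rate.

**Theorem B.** *There is an absolute constant $C'$ with the following property. Let $G$ be any abelian group, let $E,F$ be vector spaces over any field, and let $A\colon G\to\operatorname{Hom}(E,F)$ have additive defect at most $r$. Then some homomorphism $\chi\colon G\to\operatorname{Hom}(E,F)$ satisfies $\operatorname{rk}(A(g)-\chi(g))\le C'r$ for all $g$. In particular $R(G,r,k)\le C'r$.*

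**Theorem C.** *Let $\mathcal O$ be the ring of integers of a number field, and let $d\geq3$. The conclusion of Theorem A holds for $G=\mathrm{SL}_d(\mathcal O)$ and finite-dimensional $V$ over any finite or algebraically closed field, with a constant depending only on $d$ and $\mathcal O$.*

Call $G$ *strictly $k$-stable* if for each $\varepsilon>0$ there is $\eta>0$ such that, for all $n$, every $f\colon G\to\mathrm{GL}_n(k)$ of defect at most $\eta n$ is uniformly within rank $\varepsilon n$ of a homomorphism to $\mathrm{GL}_n(k)$.

**Theorem D.** *An amenable group is strictly $k$-stable if and only if its finite-dimensional irreducible representations over $k$ have bounded dimension.*

For example, $\mathbb Z$ is strictly stable over $\mathbb C$ and $\mathbb R$, but not over $\mathbb Q$ or a finite field. So the extra dimensions in Theorem A are necessary.

Commutativity cannot be weakened to amenability in Theorem B. Give $k^n\times k^n\times M_n(k)$ the product $(a,b,c)(a',b',c')=(a+a',b+b',c+c'+ab'^{\mathsf T})$. The map $(a,b,c)\mapsto c$ has additive defect $1$, but every additive homomorphism vanishes on the commutator subgroup $M_n(k)$.

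Our constants are very large. We do not treat the version of the Kazhdan–Ziegler question for polynomials of degree at least $3$. Nor do we treat the setting of [GP] in which only a small proportion of pairs have low-rank defect.

### Method

Bartholdi [Bar, §1] rounds almost-invariant objects by taking the largest maximizer of a supermodular function minus $t\cdot\dim$. These maximizers are canonical and monotone, and they satisfy a coarea formula in $t$. The idea has its roots in Harder–Narasimhan theory and in Fujishige's work on submodular functions.

We apply it to the function $L\mapsto\mathbb E\dim(L\cap A_\omega)$. This gives a canonical and Lipschitz "barycentre" of a family of subspaces $A_\omega$, which replaces averaging in Hilbert space. With it we halve the defect of $f$ at a cost of rank $O(r)$, and then we iterate.

## 2. Barycentres of subspaces

### Notation

For subspaces $A,B$ of a vector space put
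$$\delta(A,B)=\dim A/(A\cap B),\qquad \Delta(A,B)=\delta(A,B)+\delta(B,A).$$
The function $\delta$ satisfies the triangle inequality, and it does not increase under linear images or preimages. For linear maps $S,T$, both $\delta(SA,TA)$ and $\delta(S^{-1}B,T^{-1}B)$ are at most $\operatorname{rk}(S-T)$.

Call $A,B$ *commensurable* if $\Delta(A,B)<\infty$. On each commensurability class fix a relative dimension $|L|=\delta(L,L_0)-\delta(L_0,L)$, where $L_0$ is a member of the class. Then $|A|-|B|=\delta(A,B)-\delta(B,A)$ and $|A+B|+|A\cap B|=|A|+|B|$.

For a linear map $T$ put $e(T)=\dim\ker T+\dim\operatorname{coker}T$, so that $e(ST)\le e(S)+e(T)$. For each $T$ with $e(T)<\infty$, fix a generalized inverse $T^\dagger$ with
$$e(T^\dagger)=e(T),\qquad\operatorname{rk}(1-T^\dagger T)=\dim\ker T,\qquad \operatorname{rk}(1-TT^\dagger)=\dim\operatorname{coker}T.$$
The index $\dim\ker T-\dim\operatorname{coker}T$ is additive under composition and unchanged by finite-rank perturbations. A map $T$ of index zero differs from an isomorphism by a map of rank $\dim\ker T$.

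A *mean* $\mathbb E$ on a set $\Omega$ is a positive normalized linear functional on the bounded real functions. A family $A=(A_\omega)_{\omega\in\Omega}$ of subspaces is *bounded* if $\sup\Delta(A_\omega,A_{\omega'})<\infty$. For such a family, for $0<t<1$, and for $L$ commensurable with the $A_\omega$, put
$$\Phi^A_t(L)=\mathbb E|L\cap A_\omega|-t|L|,$$
$$\kappa_t(A,L)=\mathbb E\big[(1-t)\delta(A_\omega,L)+t\,\delta(L,A_\omega)\big]=(1-t)\mathbb E|A_\omega|-\Phi^A_t(L).$$

The next lemma adapts the density, coarea and comparison lemmas of [Bar].

**Lemma 2.1.** *The function $\Phi^A_t$ has a largest maximizer $A^t$, called the barycentre at parameter $t$. It commutes with linear isomorphisms and is unchanged by mean-preserving permutations of $\Omega$. A constant family is its own barycentre. For bounded families $A,B$ the following hold.*

*(a) If $A_\omega\le B_\omega$ for all $\omega$ and $t\ge t'$, then $A^t\le B^{t'}$.*

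*(b) If the members of $A$ and $B$ are commensurable, then $\int_0^1\delta(A^t,B^t)\,dt\le\mathbb E\,\delta(A_\omega,B_\omega)$.*

*(c) For $L$ commensurable with the $A_\omega$,*
$$t\,\delta(A^t,L)\le \mathbb E\,\delta(A_\omega,L),\qquad (1-t)\,\delta(L,A^t)\le\mathbb E\,\delta(L,A_\omega).$$

*(d) For $a\ge1$,*
$$\mathbb E_{\omega_1}\cdots\mathbb E_{\omega_a}\delta(A^t,A_{\omega_1}+\dots+A_{\omega_a})\le(1-t)^{a-1}\,\mathbb E\,\delta(A^t,A_\omega).$$

*Proof.* The function $\Phi=\Phi_t^A$ is supermodular:
$$\Phi(L+L')+\Phi(L\cap L')\ge\Phi(L)+\Phi(L').$$
The formula for $\kappa_t$ shows that $\Phi$ is bounded above, and that $|L|$ is bounded on the set where $\Phi\ge\sup\Phi-1$.

We use a standard argument (compare [BdS, Lemma 2]). Choose a maximizing sequence $(L_i)$ on which $|L_i|$ is constant and as large as possible. By supermodularity $(L_i+L_{i+1})$ is also maximizing, so $L_i=L_{i+1}$ for large $i$. The eventual value is a maximizer. Its sum with any other maximizer is again a maximizer, so it contains them all. The naturality statements are immediate. For a constant family, $\kappa_t$ vanishes only at the constant value.

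(a) Let $L=A^t$ and $L'=B^{t'}$, and note that $\delta(L,L')<\infty$. The space $(L\cap A_\omega)/(L\cap L'\cap A_\omega)$ embeds in $((L+L')\cap B_\omega)/(L'\cap B_\omega)$. Hence
$$\Phi^B_{t'}(L+L')-\Phi^B_{t'}(L')\ge\Phi^A_t(L)-\Phi^A_t(L\cap L')\ge0,$$
and so $L+L'=L'$.

(b) By (a), $t\mapsto A^t$ is decreasing. It is therefore a step function with finitely many steps on each compact subinterval of $(0,1)$. The function $h_A(t)=\max\Phi^A_t$ is convex, hence continuous, and it has slope $-|A^t|$ on each step.

Put $P_\omega=A_\omega+B_\omega$. Comparing $\Phi^P_t$ with $\Phi^B_t$ gives $0\le h_P-h_B\le\mathbb E\,\delta(A_\omega,B_\omega)$. By (a), $\delta(A^t,B^t)\le|P^t|-|B^t|$. So for $0<\alpha<\beta<1$,
$$\int_\alpha^\beta\delta(A^t,B^t)\,dt\le(h_P-h_B)(\alpha)-(h_P-h_B)(\beta)\le\mathbb E\,\delta(A_\omega,B_\omega).$$

(c) Apply (b) to $A$ and the constant family $L$, in both orders, and use monotonicity in $t$.

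(d) If $L\le A^t$ has finite codimension in $A^t$, then maximality gives
$$\mathbb E\,\delta\big(A^t,L+(A^t\cap A_\omega)\big)=\delta(A^t,L)-\mathbb E\big(|A^t\cap A_\omega|-|L\cap A_\omega|\big)\le(1-t)\delta(A^t,L).$$
Apply this repeatedly, with $L$ a partial sum of the spaces $A^t\cap A_{\omega_i}$. ∎

Barycentres need not commute with restriction to a subspace. The next lemma bounds the failure by the increments of monotone quantities. Write $\langle\cdot\rangle$ for the average over $t\in[1/3,2/3]$, and set
$$\kappa(A)=\langle\kappa_t(A,A^t)\rangle,\qquad \operatorname{sp}(A)=\mathbb E_\omega\mathbb E_{\omega'}\Delta(A_\omega,A_{\omega'}).$$
Testing with $L=A_\omega$ shows that $0\le\kappa(A)\le\operatorname{sp}(A)$.

**Lemma 2.2.** *Let $U\le U'$, and let $K'_\omega\le H'_\omega$ be bounded families in $U'$. Put $K_\omega=K'_\omega\cap U$ and $H_\omega=H'_\omega\cap U$. Suppose that $n_\omega=\dim H'_\omega/(H_\omega+K'_\omega)$ is bounded.*

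*Then $\kappa(K)\le\kappa(K')$ and $\kappa(H)\le\kappa(H')$. For $0<\gamma\le1/6$, the natural maps $i_t\colon H^t/K^t\to H'^t/K'^t$ satisfy*
$$\langle e(i_t)\rangle\le18\gamma\big(\operatorname{sp}K'+\operatorname{sp}H'\big)+(3+\gamma^{-1})\big(\kappa(K')-\kappa(K)+\kappa(H')-\kappa(H)\big)+\mathbb E\,n_\omega.$$

*Proof.* The maps $i_t$ exist, and $H^t\le U$, by Lemma 2.1(a). Let a bar denote the image in $U'/U$. For subspaces $X,Y\le U'$,
$$\delta(X,Y)\ge\delta(X\cap U,Y\cap U)+\delta(\bar X,\bar Y).$$
Indeed, the kernel of the surjection $X/(X\cap Y)\to\bar X/(\bar X\cap\bar Y)$ contains the image of $X\cap U$.

Let $(A,A')$ be either $(K,K')$ or $(H,H')$. For $t\in[1/3,2/3]$ put $L_t=A'^t\cap U\ge A^t$ and $\epsilon^A_t=\kappa_t(A',A'^t)-\kappa_t(A,A^t)$. The last inequality gives
$$\epsilon^A_t\ge\big(\kappa_t(A,L_t)-\kappa_t(A,A^t)\big)+\tfrac13\mathbb E\,\Delta\big(\overline{A'_\omega},\overline{A'^t}\big).\tag{2.1}$$
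Both terms on the right are nonnegative. In particular $\kappa(A)\le\kappa(A')$, and
$$\Phi^A_t(A^t)-\epsilon_t^A+\gamma|L_t|\le\Phi^A_{t-\gamma}(L_t)\le\Phi^A_{t-\gamma}(A^{t-\gamma})\le\Phi^A_t(A^t)+\gamma|A^{t-\gamma}|.$$
Thus $\dim L_t/A^t\le|A^{t-\gamma}|-|A^t|+\epsilon^A_t/\gamma$. By monotonicity,
$$\big\langle|A^{t-\gamma}|-|A^t|\big\rangle\le3\gamma\,\delta(A^{1/6},A^{2/3}).$$
Lemma 2.1(c) with $L=A_\omega$, averaged over $\omega$, gives $\delta(A^{1/6},A^{2/3})\le6\operatorname{sp}A\le6\operatorname{sp}A'$. Therefore
$$\big\langle\dim (A'^t\cap U)/A^t\big\rangle\le18\gamma\operatorname{sp}A'+\gamma^{-1}\langle\epsilon^A_t\rangle.\tag{2.2}$$

Now
$$\dim\ker i_t\le\dim (K'^t\cap U)/K^t,$$
$$\dim\operatorname{coker}i_t\le\dim(H'^t\cap U)/H^t+\delta\big(\overline{H'^t},\overline{K'^t}\big).$$
We have $\delta(\overline{H'_\omega},\overline{K'_\omega})=n_\omega$. So the triangle inequality and (2.1) bound the last term by $3\epsilon^H_t+\mathbb E\,n_\omega+3\epsilon^K_t$. Average over $t$ and use (2.2). ∎

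## 3. Halving the defect

**Proposition 3.1.** *There is an absolute constant $C_0$ with the following property. Let $G$ be amenable, and let $f\colon G\to\mathrm{GL}(V)$ have defect at most $r$, where $r\ge1$. Then there are a map $f'\colon G\to\mathrm{GL}(W)$ of defect at most $r/2$ and a linear map $T\colon W\to V$ such that*
$$e(T)\le C_0r,\qquad \operatorname{rk}\big(Tf'(g)-f(g)T\big)\le C_0r\quad\text{for all }g\in G.$$

To finite tuples $u$ of group elements we will attach spaces $W(u)$, each close to $V$. The construction is invariant under left translation and functorial under inclusion of tuples. By Lemma 2.2, at some scale the transition maps are isomorphisms up to an error much smaller than $r$. Comparing $W(u)$ with $W(gu)=W(u)$ through these maps then defines $f'(g)$.

**Constants.** Put
$$q=10^4,\qquad\tau=\tfrac12\,3^{-3q},\qquad S=48+4/\tau,\qquad\gamma=1/(18qS).$$
For a multiple $N$ of $q$, put $J=3^N$ and $a=N/q+1$. Then $(2\tau)^{a-1}J^3=1$. Fix $N$ so large that $a\le3^{N/2}$ and
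$$\frac2N\Big((3+\gamma^{-1})S+\tau^{-1}+1+3a\Big)\le\frac7q.\tag{3.1}$$
This is possible because the left side tends to $6/q$. All these constants are absolute, and constants implied by $O(\cdot)$ may depend on them. We write $X\approx Y$ if $\operatorname{rk}(X-Y)=O(r)$.

**Means.** Fix a left-invariant mean on $G$. On tuples we use the iterated mean, with the first coordinate outermost. It is invariant under left translation. If a function depends only on a subsequence of the coordinates, its mean equals the iterated mean over that subsequence. We never interchange two means.

### Step 1. Many almost parallel sections

For $z\in G$ and $\mathbf x=(x_1,\dots,x_4)\in G^4$ let
$$I(z,\mathbf x)=\sum_{i=1}^4\operatorname{im}\big(f(x_i)-f(z)f(z^{-1}x_i)\big).$$
For $\zeta=(z_1,\dots,z_m)$ let $B(\zeta,\mathbf x)=\bigcap_iI(z_i,\mathbf x)$. The numbers $\beta(m)=\mathbb E_\zeta\mathbb E_{\mathbf x}\dim B(\zeta,\mathbf x)$ are nonincreasing and lie in $[0,4r]$. Fix $1\le m\le J$ with $\beta(m)-\beta(m+1)\le4r/J$.

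Call an element $\zeta\in G^m$ a *block*, and write $z(\zeta)=z_1$ for its first entry. A *word* of length $j$ is a sequence $u=(\zeta_1,\dots,\zeta_j)$ of blocks, where $1\le j\le J$. For words of any fixed length,
$$\mathbb E_u\mathbb E_{\mathbf x}\dim\sum_lB(\zeta_l,\mathbf x)\le8r.\tag{3.2}$$
To see this, introduce an outermost variable $z_0$. The dimension is at most $4r+\sum_l\delta(B(\zeta_l,\mathbf x),I(z_0,\mathbf x))$, and each summand has mean $\beta(m)-\beta(m+1)$.

For a block $\zeta$ and $x\in G$ put
$$M(\zeta,x)=\big\{\xi\in V:\ f(z_i^{-1}x)f(z_1^{-1}x)^{-1}\xi=f(z_i^{-1}z_1)\xi\ \text{ for }2\le i\le m\big\}.$$
This subspace has codimension at most $Jr$. Let $Q(\zeta)$ be the barycentre of the family $x\mapsto M(\zeta,x)$ at parameter $1-J^{-2}$. Since $M(g\zeta,gx)=M(\zeta,x)$, we have $Q(g\zeta)=Q(\zeta)$. By Lemma 2.1(c) and (d),
$$\operatorname{codim}Q(\zeta)\le J^3r,\qquad \mathbb E_x\mathbb E_{x'}\,\delta\big(Q(\zeta),M(\zeta,x)+M(\zeta,x')\big)\le r/J.\tag{3.3}$$

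For $y=(x,x')\in G^2$, choose linear maps $p,p'\colon Q(\zeta)\to V$ whose sum is the inclusion, such that
$$p\xi\in M(\zeta,x)\ \text{ and }\ p'\xi\in M(\zeta,x')\quad\text{whenever }\xi\in M(\zeta,x)+M(\zeta,x').$$
Make this choice depend only on the three subspaces involved. Define maps $Q(\zeta)\to V$ by
$$\sigma_{y,\zeta}=f(z_1^{-1}x)^{-1}p+f(x^{-1}x')f(z_1^{-1}x')^{-1}p',\qquad\tilde\sigma_{y,\zeta}=f(x)\sigma_{y,\zeta},\qquad\lambda_\zeta=f(z_1)|_{Q(\zeta)}.$$
Then $\sigma_{gy,g\zeta}=\sigma_{y,\zeta}$.

For a word $u$, let $U(u)=\bigoplus_lQ(\zeta_l)$, an external direct sum. Let $\sigma_{y,u},\tilde\sigma_{y,u},\lambda_u\colon U(u)\to V$ be the maps given on the summands by those above.

**Claim.** *We have $\operatorname{rk}(\tilde\sigma_{y,\zeta}-\lambda_\zeta)\le3r$. For words of any fixed length,*
$$\mathbb E_u\mathbb E_y\mathbb E_{y'}\operatorname{rk}(\tilde\sigma_{y,u}-\tilde\sigma_{y',u})\le12r.\tag{3.4}$$

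The point of (3.4) is that the bound does not grow with the length of $u$.

*Proof.* Fix a block $\zeta$ and put $\theta_x=f(x)f(z_1^{-1}x)^{-1}$. Then $\operatorname{rk}(\theta_x-f(z_1))\le r$. The map $\tilde\sigma_{y,\zeta}-\theta_xp-\theta_{x'}p'$ takes values in
$$D_y=\operatorname{im}\big(f(x)f(x^{-1}x')-f(x')\big).$$
This space has dimension at most $r$ and does not depend on $\zeta$. The first assertion follows.

Suppose that $\xi_i\in M(\zeta,x_i)$ and $\xi_1+\dots+\xi_4=0$. Put $\eta_i=f(z_1^{-1}x_i)^{-1}\xi_i$. By the definition of $M$, we have $\sum_if(z^{-1}x_i)\eta_i=0$ for every entry $z$ of $\zeta$. Hence
$$\sum_i\theta_{x_i}\xi_i=\sum_i\big(f(x_i)-f(z)f(z^{-1}x_i)\big)\eta_i\in I(z,\mathbf x)$$
for every such $z$. That is, $\sum_i\theta_{x_i}\xi_i\in B(\zeta,\mathbf x)$.

Now let $y=(x_1,x_2)$ and $y'=(x_3,x_4)$. Suppose that $\xi\in Q(\zeta)$ lies in both $M(\zeta,x_1)+M(\zeta,x_2)$ and $M(\zeta,x_3)+M(\zeta,x_4)$. Subtracting its two decompositions, we obtain
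$$(\tilde\sigma_{y,\zeta}-\tilde\sigma_{y',\zeta})\xi\in D_y+D_{y'}+B(\zeta,\mathbf x).$$
By (3.3), such $\xi$ form a subspace of mean codimension at most $2r/J$ in $Q(\zeta)$. Sum over the blocks of $u$ and use (3.2). The left side of (3.4) is then at most $2r+8r+J\cdot2r/J$. ∎

### Step 2. An almost invariant subspace covered by the sections

Consider the bounded family $A_\zeta=f(z(\zeta))Q(\zeta)=\operatorname{im}\lambda_\zeta$, indexed by blocks. We have $\delta(f(g)A_\zeta,A_{g\zeta})\le r$. By Lemma 2.1(b) and naturality,
$$\int_0^1\delta(f(g)A^t,A^t)\,dt\le r\qquad\text{for every }g.$$
On $[1-2\tau,1-\tau]$ the function $t\mapsto A^t$ has finitely many steps, so the integral over this interval commutes with $\mathbb E_g$. Hence, for some $t$ in this interval, $V'=A^t$ satisfies
$$\mathbb E_g\,\delta(f(g)V',V')\le r/\tau.\tag{3.5}$$
By Lemma 2.1(c), $\operatorname{codim}V'\le J^3r/\tau$. The spaces $V'$ and $f(g)V'$ have the same finite codimension, so (3.5) also holds with the arguments of $\delta$ reversed.

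By Lemma 2.1(d), the mean of $\delta(V',A_{\zeta_1}+\dots+A_{\zeta_a})$ is at most $(2\tau)^{a-1}J^3r=r$. For a word $u$ of length at least $a$ and $y=(x,x')$, the Claim gives
$$\delta(V',\operatorname{im}\sigma_{y,u})=\delta(f(x)V',\operatorname{im}\tilde\sigma_{y,u})\le\delta(f(x)V',V')+\delta\Big(V',\sum_{l\le a}A_{\zeta_l}\Big)+3ar.$$
So for words of any fixed length in $[a,J]$,
$$\mathbb E_u\mathbb E_y\,\delta(V',\operatorname{im}\sigma_{y,u})\le(\tau^{-1}+1+3a)r.\tag{3.6}$$

### Step 3. The spaces $W(u)$

Define two families in $U(u)$, indexed by $y\in G^2$:
$$K(u)_y=\ker\sigma_{y,u},\qquad H(u)_y=\sigma_{y,u}^{-1}(V').$$
By the Claim, $\Delta(K(u)_y,\ker\lambda_u)\le6Jr$. Also $\operatorname{codim}H(u)_y\le\operatorname{codim}V'$. So both families are bounded. For $t\in[1/3,2/3]$ set
$$W_t(u)=H(u)^t/K(u)^t.$$
If $u$ is a subsequence of $u'$, then $U(u)\le U(u')$, and the families for $u$ are the restrictions of those for $u'$. We obtain *transition maps* $i\colon W_t(u)\to W_t(u')$, which are compatible with composition. By invariance of the mean, $W_t(gu)=W_t(u)$, and translating both words by $g$ leaves the transition map unchanged.

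By Lemma 2.1(c) and (3.3), uniformly in $t\in[1/3,2/3]$,
$$\Delta(K(u)^t,\ker\lambda_u)=O(r),\qquad\operatorname{codim}H(u)^t=O(r),\qquad\operatorname{codim}\operatorname{im}\lambda_u=O(r).\tag{3.7}$$
Let $T_u\colon W_t(u)\to V$ be a linear section $W_t(u)\to H(u)^t$ followed by $\lambda_u$. The map $\lambda_u$ has rank $O(r)$ on $K(u)^t$, so changing the section changes $T_u$ only by rank $O(r)$. Using (3.7), $\lambda_{u'}|_{U(u)}=\lambda_u$ and $\lambda_{gu}\approx f(g)\lambda_u$, we get
$$e(T_u)=O(r),\qquad T_{u'}\,i\approx T_u,\qquad T_{gu}\approx f(g)T_u.\tag{3.8}$$
In particular, every transition map has $e(i)=O(r)$.

### Step 4. A scale at which the transition maps are nearly isomorphisms

For $y=(x,x')$ we have $K(u)_y=\ker\tilde\sigma_{y,u}$ and $H(u)_y=\tilde\sigma_{y,u}^{-1}(f(x)V')$. So (3.4) and (3.5) give
$$\mathbb E_u\big[\operatorname{sp}K(u)+\operatorname{sp}H(u)\big]\le24r+(24r+4r/\tau)=Sr.\tag{3.9}$$
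Define the potential
$$\Psi(u)=(3+\gamma^{-1})\big(\kappa(K(u))+\kappa(H(u))\big)-\mathbb E_y\,\delta(V',\operatorname{im}\sigma_{y,u}).$$

Let $u$ be a subsequence of $u'$. The map $\sigma_{y,u'}$ identifies $H(u')_y/K(u')_y$ with $V'\cap\operatorname{im}\sigma_{y,u'}$, and it carries $H(u)_y$ onto $V'\cap\operatorname{im}\sigma_{y,u}$. Hence the number $n_y$ of Lemma 2.2 is
$$n_y=\delta(V',\operatorname{im}\sigma_{y,u})-\delta(V',\operatorname{im}\sigma_{y,u'}).$$
That lemma now gives $\Psi(u)\le\Psi(u')$ and
$$\big\langle e(W_t(u)\to W_t(u'))\big\rangle\le18\gamma\big(\operatorname{sp}K(u')+\operatorname{sp}H(u')\big)+\Psi(u')-\Psi(u).\tag{3.10}$$

Let $\psi(j)$ be the mean of $\Psi$ over words of length $j$. It is nondecreasing. For $a\le j\le J$, (3.6) and (3.9) give
$$-(\tau^{-1}+1+3a)r\le\psi(j)\le(3+\gamma^{-1})Sr.$$
By (3.1) and the pigeonhole principle, there is $j=3^\nu$ with $N/2\le\nu<N$ such that $\psi(3j)-\psi(j)\le7r/q$.

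From now on $u,v,w$ are words of this length $j$, and juxtaposition denotes concatenation. Consider the nine transition maps corresponding to the inclusions
$$u,v\subset uv;\qquad u,w\subset uw;\qquad v,w\subset vw;\qquad uv,\,uw,\,vw\subset uvw.$$
Let $\varepsilon_t(u,v,w)$ be the sum of $e(i)$ over these nine maps. By (3.9) and (3.10),
$$\mathbb E_u\mathbb E_v\mathbb E_w\langle\varepsilon_t(u,v,w)\rangle\le9\,(r/q+7r/q)<r/100.$$

The functions $t\mapsto\varepsilon_t(u,v,w)$ are uniformly bounded by (3.8). They have a uniformly bounded number of steps, by (3.7) and monotonicity of barycentres. Their Riemann sums therefore converge uniformly in $(u,v,w)$, and the average over $t$ commutes with the means.

Put $\varepsilon_0=r/50$. We can thus fix $t$, and then fix $u$, so that $\mathbb E_v\mathbb E_w\,\varepsilon_t(u,v,w)<\varepsilon_0$. Drop $t$ from the notation. By translation invariance,
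$$\mathbb E_v\mathbb E_w\,\varepsilon(gu,v,w)<\varepsilon_0\qquad\text{for every }g\in G.\tag{3.11}$$

### Step 5. The new approximate representation

For any words $b,v$ of length $j$ define
$$\Gamma_{b,v}=(i_{b\to bv})^\dagger\, i_{v\to bv}\colon W(v)\to W(b).$$
Then $\Gamma_{gb,gv}=\Gamma_{b,v}$, and $T_b\Gamma_{b,v}\approx T_v$ by (3.8). We claim that
$$e(\Gamma_{b,v}),\ e(\Gamma_{b,w})\le\varepsilon(b,v,w),\qquad\operatorname{rk}(\Gamma_{b,v}\Gamma_{v,w}-\Gamma_{b,w})\le2\varepsilon(b,v,w).\tag{3.12}$$
The first two bounds are clear. For the third, let $\iota_b,\iota_v,\iota_w$ be the transition maps into $W(bvw)$. Then $\operatorname{rk}(\iota_b\Gamma_{b,v}-\iota_v)\le e(i_{b\to bv})$, and similarly for the pairs $(v,w)$ and $(b,w)$. So $\iota_b(\Gamma_{b,v}\Gamma_{v,w}-\Gamma_{b,w})$ has rank at most $\varepsilon(b,v,w)$. Since also $\dim\ker\iota_b\le\varepsilon(b,v,w)$, (3.12) follows.

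Set $W=W(u)$ and $T=T_u$, and recall that $W(gu)=W$ for all $g$. Given $g$, use (3.11) to choose $v$ such that
$$\varepsilon^*(w)=\varepsilon(u,v,w)+\varepsilon(gu,v,w)$$
has mean less than $2\varepsilon_0$. Let $F_g=\Gamma_{u,v}\Gamma_{gu,v}^\dagger\in\operatorname{End}(W)$. By (3.8),
$$TF_g\approx T_v\Gamma_{gu,v}^\dagger\approx T_{gu}\Gamma_{gu,v}\Gamma_{gu,v}^\dagger\approx T_{gu}\approx f(g)T.$$
Since $f(g)$ is invertible, $F_g$ has index zero. Choose $f'(g)\in\mathrm{GL}(W)$ with $\operatorname{rk}(f'(g)-F_g)=\dim\ker F_g$. By (3.12), this rank is at most $\varepsilon^*(w)$ for every $w$. In particular $Tf'(g)\approx f(g)T$, as required.

It remains to bound the defect of $f'$. Compare in turn the four maps
$$F_g\Gamma_{gu,w},\qquad F_g\Gamma_{gu,v}\Gamma_{v,w},\qquad\Gamma_{u,v}\Gamma_{v,w},\qquad\Gamma_{u,w}.$$
By (3.12), the successive differences have ranks at most $2\varepsilon(gu,v,w)$, $\varepsilon(gu,v,w)$ and $2\varepsilon(u,v,w)$. Therefore
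$$\mathbb E_w\operatorname{rk}\big(f'(g)\Gamma_{gu,w}-\Gamma_{u,w}\big)\le4\,\mathbb E_w\,\varepsilon^*(w)\le8\varepsilon_0\qquad\text{for all }g.\tag{3.13}$$
Apply this to $h$ and substitute $g^{-1}w$ for $w$. By translation invariance,
$$\mathbb E_w\operatorname{rk}\big(f'(h)\Gamma_{ghu,w}-\Gamma_{gu,w}\big)\le8\varepsilon_0.$$
Combining this with (3.13) for $g$ and for $gh$ gives
$$\mathbb E_w\operatorname{rk}\Big(\big(f'(g)f'(h)-f'(gh)\big)\Gamma_{ghu,w}\Big)\le24\varepsilon_0.$$
By (3.11) and (3.12), the cokernel of $\Gamma_{ghu,w}$ has mean dimension at most $\varepsilon_0$. Hence
$$\operatorname{rk}\big(f'(g)f'(h)-f'(gh)\big)\le25\varepsilon_0=r/2.$$
This proves Proposition 3.1. ∎

### Proof of Theorem A

Apply Proposition 3.1 repeatedly, with the integer defect bounds $r,\lfloor r/2\rfloor,\lfloor r/4\rfloor,\dots$, until the defect is zero. Compose the comparison maps. With $D=2C_0r$, we obtain a representation $\rho_0$ on a space $W$ and a map $T\colon W\to V$ such that
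$$e(T)\le D,\qquad \operatorname{rk}\big(T\rho_0(g)-f(g)T\big)\le D.$$
Let $s=\dim\ker T$ and $s'=\dim\operatorname{coker}T$. The map $T\oplus0\colon W\oplus k^{s'}\to V\oplus k^s$ has index zero, so it is within rank $D$ of an isomorphism $\hat T$. Then $\rho=\hat T(\rho_0\oplus1)\hat T^{-1}$ is uniformly within rank $3D$ of $f\oplus1$. ∎

## 4. The Kazhdan–Ziegler problem and strict stability

We need a form of Wagner's theorem on almost invariant subspaces (see [KP]). For amenable groups, barycentres give it with a linear bound.

**Lemma 4.1.** *Let $G$ be amenable.*

*(a) Let $L$ be a subspace of a representation of $G$, with $\delta(gL,L)\le s$ for all $g$. Then there is an invariant subspace $L'$ with $\delta(L,L')\le 2s$ and $\delta(L',L)\le2s$.*

*(b) Let $\pi_1,\pi_2$ be representations on $U_1,U_2$. Let $T\colon U_1\to U_2$ satisfy $e(T)\le s$ and $\operatorname{rk}(T\pi_1(g)-\pi_2(g)T)\le s$ for all $g$. Then there are invariant subspaces $N_i\le P_i\le U_i$, with $\dim N_i\le 3s$ and $\operatorname{codim}P_i\le3s$, such that $P_1/N_1\cong P_2/N_2$ as representations.*

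*Proof.* (a) We also have $\delta(L,gL)=\delta(g^{-1}L,L)\le s$. Let $L'$ be the barycentre of $(gL)_{g\in G}$ at parameter $1/2$. It is invariant by naturality, and Lemma 2.1(c) gives the bounds.

(b) Apply (a) to the graph of $T$ in $U_1\oplus U_2$. Let $N_i=L'\cap U_i$, and let $P_i$ be the projection of $L'$ to $U_i$. Both quotients $P_i/N_i$ are isomorphic to $L'/(N_1\oplus N_2)$. ∎

### Proof of Theorem B

Let $r\ge1$. By iteration, it suffices to find a map within rank $O(r)$ of $A$ whose additive defect is at most $r/2$.

**Factoring the defect through a small space.** The map
$$f(g)=\begin{pmatrix}1&A(g)\\0&1\end{pmatrix}\in\mathrm{GL}(F\oplus E)$$
has defect at most $r$. Theorem A gives a representation $\rho\approx f\oplus1$ on $W=F\oplus E\oplus k^s$. By Lemma 4.1(a), there is a $\rho$-invariant subspace $F_1$ with $\Delta(F,F_1)=O(r)$.

The operator $(f(g)\oplus 1)-1$ kills $F$ and has image in $F$. So $\rho(g)-1$ has rank $O(r)$ on both $F_1$ and $W/F_1$. Apply Lemma 4.1(b) to each of these representations, comparing it by the identity map with the trivial action on the same space. We obtain invariant subspaces
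$$0\le N\le P\le N'\le P'\le W,\qquad P\le F_1\le N'.$$
Here $G$ acts trivially on $P/N$ and $P'/N'$, while $N$, $N'/P$ and $W/P'$ have dimension $O(r)$.

Split this flag linearly as $W=W_1\oplus\dots\oplus W_5$. Then $\rho$ is block upper triangular, the blocks $\rho_{22}$ and $\rho_{44}$ are identities, and $W_1,W_3,W_5$ have dimension $O(r)$. Regarding blocks as operators on $W$, we have
$$\rho(g)-1\approx\rho_{24}(g),\qquad\rho_{24}(gh)=\rho_{24}(g)+\rho_{24}(h)+\rho_{23}(g)\rho_{34}(h).$$
Put $A_1(g)=\operatorname{pr}_F\,\rho_{24}(g)|_E$. Then $A_1(g)\approx A(g)$, and
$$\omega(g,h):=A_1(gh)-A_1(g)-A_1(h)$$
has image in $I_g=\operatorname{pr}_F\,\rho_{23}(g)W_3$. We have $\dim I_g\le C_1r$ for an absolute constant $C_1\ge1$. Since $G$ is abelian, $\omega$ is symmetric, so
$$\operatorname{im}\omega(g,h)\le I_g\cap I_h.$$

**Removing the common part.** We now use that independent small subspaces meet mostly inside one fixed small subspace. A different form of this principle appears in [GP, Proposition 1.3].

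Let $Z$ be the barycentre of $(I_g)_{g\in G}$ at parameter $t=1/(6C_1)$. By Lemma 2.1(c), $\dim Z=O(r)$. Let $\pi$ be a projection of $F$ with kernel $Z$. Fix $g$ and put $Y=I_g+Z$. By the modular law and maximality of $Z$,
$$\mathbb E_h\dim(\pi I_g\cap\pi I_h)=\mathbb E_h\big[\dim(Y\cap I_h)-\dim(Z\cap I_h)\big]\le t\dim Y/Z\le r/6.$$
Hence $\mathbb E_h\operatorname{rk}\pi\omega(g,h)\le r/6$ for every $g$.

Apply $\pi$ to the cocycle identity
$$\omega(g,h)=\omega(g,hx)+\omega(h,x)-\omega(gh,x),$$
take ranks, and average over $x$. This gives $\operatorname{rk}\pi\omega(g,h)\le r/2$ for all $g,h$. So $\pi A_1$ has additive defect at most $r/2$, and $\pi A_1(g)\approx A(g)$. ∎

### Proof of Theorem D

Suppose that the finite-dimensional irreducible representations have dimension at most $D_0$. Let $f\colon G\to\mathrm{GL}_n(k)$ have defect $r\ge1$, and take $\rho$ on $k^{n+s}$ from Theorem A. A composition series provides an invariant subspace $P$ with $n-D_0<\dim P\le n$.

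Define $T\colon P\oplus k^{n-\dim P}\to k^n$ to be the coordinate projection on $P$ and zero on the other summand. It intertwines $\rho|_P\oplus1$ with $f$ up to rank $Cr$, and it is within rank $s+D_0$ of an isomorphism. Conjugating by that isomorphism gives a representation on $k^n$ within rank $3Cr+2D_0\le(3C+2D_0)r$ of $f$. So $G$ is strictly stable.

For the converse we compress an irreducible representation, as in [BC, Bac]. Let $\pi$ be irreducible on $k^{n+1}$, and let $\iota\colon k^n\to k^{n+1}$ be the inclusion. The upper left $n\times n$ corner of $\pi(g)$ has rank at least $n-1$, so it is within rank $1$ of some $f(g)\in\mathrm{GL}_n(k)$. Then $f$ has defect at most $4$, and $\operatorname{rk}(\iota f(g)-\pi(g)\iota)\le2$.

Suppose that a representation on $k^n$ is uniformly within rank $D$ of $f$. By Lemma 4.1(b), $\pi$ has a subquotient whose dimension is at least $n+1-6(D+2)$ and at most $n$. By irreducibility this subquotient is zero, so $D\ge(n+1)/6-2$. If $n$ can be arbitrarily large, strict stability fails. ∎

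## 5. Special linear groups

Let $G=\mathrm{SL}_d(\mathcal O)$ with $d\ge3$. For an integer $q\ge1$, let $E(q)$ be the normal closure of the elementary matrices $e_{ij}(\alpha)$ with $\alpha\in q\mathcal O$. We use the following results of Carter–Keller [CK] and Carter–Keller–Paige [Mor, §3]; see also [BOT, §5]. There is $\ell=\ell(d,\mathcal O)$ such that:

1. Every element of $G$ is a product of at most $\ell$ elementary matrices.
2. For every $q\ge1$, the subgroup $E(q)$ has finite index, and each of its elements is a product of at most $\ell$ conjugates of matrices $e_{ij}(\alpha)$ with $\alpha\in q\mathcal O$.

In this section, implied constants may depend on $\ell$. Let $f\colon G\to\mathrm{GL}_n(k)$ have defect at most $r$. Apply Theorem A to each group $e_{ij}(\mathcal O)$ and pad with trivial summands. This gives homomorphisms $\rho_{ij}\colon\mathcal O\to\mathrm{GL}_{n_1}(k)$, with $n_1=n+O(r)$, such that
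$$\rho_{ij}(\alpha)\approx f(e_{ij}(\alpha))\oplus1.$$

### Proof of Theorem C for finite $k$

Here we follow the method of [BOT, BC]. Let $q=|\mathrm{GL}_{n_1}(k)|$. Every $\rho_{ij}$ is trivial on $q\mathcal O$, so $f(e_{ij}(\alpha))\approx1$ for $\alpha\in q\mathcal O$. Also $f(1)\approx1$, since $f(1)$ is invertible. For such an elementary matrix $b$ and any $g\in G$,
$$f(gbg^{-1})\approx f(g)f(g^{-1})\approx1.$$
By (2), $f\approx1$ uniformly on $E(q)$.

Evaluating $f$ on coset representatives therefore defines a map on the finite group $G/E(q)$ that has defect $O(r)$ and pulls back to within rank $O(r)$ of $f$. Apply Theorem A to this map. The resulting constant does not depend on $q$, and hence not on $k$. Call it $C_2$, and take it to be an integer.

### Proof of Theorem C for algebraically closed $k$

Using (1), write each $g\in G$ as a product of at most $\ell$ elementary matrices. Let $f_1(g)$ be the corresponding product of values of the $\rho_{ij}$. Then $f_1\approx f\oplus1$, so $f_1$ has defect $r_1=O(r)$. The additive group of $\mathcal O$ is finitely generated. Hence $f_1$ takes all its values in $\mathrm{GL}_{n_1}(R)$ for a single finitely generated subring $R\le k$.

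Put $D=C_2r_1$. Consider the problem of finding a representation $\rho$ of dimension $n_1+D$ with
$$\operatorname{rk}\big(\rho(g)-f_1(g)\oplus1\big)\le D\qquad\text{for all }g\in G.$$
This is a system of polynomial equations over $R$ in finitely many unknowns. The unknowns are the entries of the images of a finite generating set of $G$ and of their inverses. The equations express the relations of $G$ and the vanishing of minors of size $D+1$.

Under any homomorphism from $R$ to a finite field, $f_1$ becomes a map of defect at most $r_1$, since vanishing minors still vanish. By the finite case, after padding, the specialized system has a solution.

Suppose that the system had no solution in $k$. By the Nullstellensatz, its equations would generate the unit ideal over $k$, and hence over the fraction field of $R$. The ideal they generate over $R$ would then contain a nonzero $c\in R$. But the nonzero finitely generated ring $R[1/c]$ has a finite field as a quotient. Over that field the system has no solution, which is a contradiction. So the required $\rho$ exists over $k$. ∎

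## References

- **[Bac]** B. Bachner, *Uniform rank-metric stability of Lie algebras and groups*, arXiv:2408.15614.
- **[Bar]** L. Bartholdi, *Amenability of Lie, Group and Hopf algebras*, arXiv:2609.10373.
- **[BC]** O. Becker, M. Chapman, *Stability of approximate group actions: uniform and probabilistic*, arXiv:2005.06652.
- **[BdS]** E. Breuillard, N. de Saxcé, *A subspace theorem for manifolds*, arXiv:2101.04055.
- **[BOT]** M. Burger, N. Ozawa, A. Thom, *On Ulam stability*, arXiv:1010.0565.
- **[CK]** D. Carter, G. Keller, *Bounded elementary generation of $\mathrm{SL}_n(\mathcal O)$*, Amer. J. Math. 105 (1983).
- **[DOT]** M. De Chiffre, N. Ozawa, A. Thom, *Operator algebraic approach to inverse and stability theorems for amenable groups*, Mathematika 65 (2019).
- **[DESTV]** J. Draisma, R. H. Eggermont, T. Seynnaeve, N. Tairi, E. Ventura, *Quasihomomorphisms from the integers into Hamming metrics*, arXiv:2204.08392.
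- **[GH]** W. T. Gowers, O. Hatami, *Inverse and stability theorems for approximate representations of finite groups*, Sb. Math. 208 (2017).
- **[GP]** B. Green, S. Peluse, *A polynomial inverse theorem for the $U^4(\mathbf F_p^n)$-norm*, arXiv:2612.13906.
- **[Kaz]** D. Kazhdan, *On $\varepsilon$-representations*, Israel J. Math. 43 (1982), 315–323.
- **[KP]** D. Kazhdan, A. Polishchuk, *Almost invariant subspaces and operators*, arXiv:2107.08085.
- **[KZ]** D. Kazhdan, T. Ziegler, *Approximate cohomology*, Selecta Math. 24 (2018), 499–509.
- **[Mor]** D. W. Morris, *Bounded generation of $\mathrm{SL}(n,A)$ (after D. Carter, G. Keller, and E. Paige)*, New York J. Math. 13 (2007); arXiv:math/0503083.
- **[STV]** T. Seynnaeve, N. Tairi, A. Vargas, *One-quasihomomorphisms from the integers into symmetric matrices*, arXiv:2302.01611.
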